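\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}

\title{Ergodicity of the nonlinear monodromy of higher order Painlev\'e systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The branching of solutions of isomonodromy systems with unitary monodromy is investigated.
We prove that the pure mapping class group of a punctured surface acts either trivially or in a weakly mixing way on the irreducible $U(N)$ or $SU(N)$ representations with arbitrary prescribed local monodromies.
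For these groups, this settles the cases of genus zero and one in Goldman's ergodicity conjecture.
It applies to the Fuji-Suzuki-Tsuda system of every order.
\end{abstract}

\section{Introduction}

The analytic continuation of the sixth Painlev\'e transcendents was described by Dubrovin and Mazzocco \cite{DM} and by Iwasaki \cite{Iw} as an action of a braid group on monodromy data.
On unitary data this action is ergodic by a theorem of Goldman \cite{G2}; see \cite{CL} for its complex dynamics.
Suzuki \cite{Su} obtained from the Drinfeld-Sokolov hierarchy of type $A$ a Painlev\'e system $P_{(n+1,n+1)}$ of order $2n$, now called the Fuji-Suzuki-Tsuda system.
It governs the isomonodromic deformations of a Fuchsian system of rank $n+1$ \cite{Ts}.
We decide when the nonlinear monodromy is ergodic on unitary data, for this system and for every other Fuchsian isomonodromy system.

Let $\Sigma$ be a closed oriented surface of genus $g$ and $D\subset\Sigma$ a finite set with $2g-2+|D|>0$.
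Let $K$ be a compact connected Lie group, and fix a conjugacy class $\mathcal{C}_a\subset K$ for each $a\in D$.
We denote by $\M$ the space of conjugacy classes of representations $\rho\colon\pi_1(\Sigma\setminus D)\to K$ whose local monodromies lie in these classes and whose centralizer is the center $Z(K)$.
For $U(N)$ and $SU(N)$, the last condition is irreducibility.
The space $\M$ is a symplectic manifold of finite volume, and the pure mapping class group $\Gamma$ of $(\Sigma,D)$ acts on it.
This action is the nonlinear monodromy of the isomonodromy system.

Goldman \cite{G2} conjectured that his ergodicity theorem extends from $SU(2)$ to all compact groups.
The cases known to us are collected in Table 1; for subgroups of $\Gamma$ on closed surfaces see also \cite{Ba}.
They do not cover higher rank in genus zero, which is the case of the higher order Painlev\'e systems.
\begin{center}\small
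\begin{tabular}{|c|c|c|c|c|}
\multicolumn{5}{c}{{\bf Table 1.} Earlier results on ergodicity}\\\hline
Group& $SU(2)$& any& any& $SU(3)$\\\hline
Surface& any& $g\geq2$& $g=|D|=1$& $g=|D|=1$\\\hline
Classes& all& all& almost all& all\\\hline
Ref.& \cite{G2,GX}& \cite{PX1,PX2}& \cite{PX1}& \cite{GLX}\\\hline
\end{tabular}
\end{center}
Our results are summarized in Table 2.
Recall that an action is weakly mixing if the diagonal action on $\M\times\M$ is ergodic.
This implies that every subgroup of finite index acts ergodically.
\begin{center}\small
\begin{tabular}{|c|c|c|c|}
\multicolumn{4}{c}{{\bf Table 2.} Cases settled here}\\\hline
Group& $U(N)$, $SU(N)$& $U(N)$, $SU(N)$& simple, simply connected\\\hline
Surface& $g\geq1$& $g=0$& $g=0$, $|D|\geq4$\\\hline
Classes& all& all& all regular\\\hline
Action& weakly mixing& weakly mixing& weakly mixing\\
& & or trivial& \\\hline
Ref.& Sec.\ref{Sec:Main}& Sec.\ref{Sec:Main}& App.\ref{Sec:Other}\\\hline
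\end{tabular}
\end{center}
For a class $\mathcal{C}_a\subset U(N)$, let $m_{a,1}\geq m_{a,2}\geq\cdots$ be the multiplicities of its eigenvalues.

\begin{theorem}\label{Thm:Main}
Let $K=U(N)$ or $SU(N)$, and let $\M$ be non-empty of positive dimension.
\begin{enumerate}
\item If $g\geq1$, the action of $\Gamma$ on $\M$ is weakly mixing.
\item Let $g=0$.
If the spectrum of $\rho(\gamma)$ is non-constant on $\M$ for some simple closed curve $\gamma$, the action is weakly mixing.
Otherwise it is trivial.
\item Let $g=0$.
The action is weakly mixing if at least four classes are non-scalar and
\begin{equation}\label{Eq:Basic}
	\sum_{a\in D}(N-m_{a,1})\geq2N.
\end{equation}
\end{enumerate}
\end{theorem}

No genericity of the eigenvalues is assumed.
The trivial alternative does occur, for instance when $|D|=3$.

The Fuchsian system attached to $P_{(n+1,n+1)}$ has four singular points with multiplicities $(n,1)$, $(n,1)$, $(1^{n+1})$, $(1^{n+1})$, and these satisfy \eqref{Eq:Basic}.
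Call a solution unitary if its linear monodromy is irreducible and conjugate into $U(n+1)$.
For fixed parameters, the Riemann-Hilbert correspondence \cite{In} identifies the germs of unitary solutions at a point $t_0$, taken in the full space of initial conditions, with $\M$.
Hence we obtain
\begin{corollary}
For every $n\geq1$ and all parameters giving these multiplicities and admitting a unitary solution, the nonlinear monodromy of $P_{(n+1,n+1)}$ is weakly mixing on the unitary solutions.
In particular, the branches at $t_0$ of almost every unitary solution are dense in the set of all unitary solutions.
\end{corollary}

\begin{remark}
The inequality \eqref{Eq:Basic} is the normalization used to classify non-rigid Fuchsian systems up to middle convolution \cite{Os}.
So part 3 covers the standard Lax form of every Fuchsian Painlev\'e system, including the Garnier, Sasano and matrix Painlev\'e systems; see \cite{Ka} for those of order four.
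\end{remark}

\begin{remark}
Up to a finite quotient, a stratum of reducible $U(N)$ representations is an open subset of a product of spaces $\M$ of smaller rank.
Since weak mixing is preserved by products, Theorem \ref{Thm:Main} also decides ergodicity on these strata.
For groups of other types, we leave open the singular classes in genus zero and the remaining cases in genus one.
\end{remark}

\begin{remark}
The passage from Dehn twists to Hamiltonian flows is taken from \cite{G2,GX}.
The variation and plurisubharmonicity of the Hodge norm are classical; cf. \cite{Fo,To}.
The pairing \eqref{Eq:Kernel} below was used by Landesman and Litt \cite{LL} to study finite orbits.
The step that we believe to be new is to regard the \emph{area of an invariant hypersurface} as a plurisubharmonic function on the moduli space of curves.
It reduces ergodicity to a density property of the quadratic Hitchin flows.
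\end{remark}

Section \ref{Sec:Pre} prepares the twist flows and the Hodge norm.
In Section \ref{Sec:Wall}, we show that a non-ergodic action has an invariant hypersurface, and we restrict its conormal directions.
Such a hypersurface is excluded in Section \ref{Sec:Hitchin} by means of spectral curves.
The proof of Theorem \ref{Thm:Main} is completed in Section \ref{Sec:Main}.

\section{Unitary monodromy data}\label{Sec:Pre}

Throughout this section and the next, $K$ is any compact connected group and $\M$ is assumed non-empty and connected.
In all our applications $\M$ is a Zariski open subset of an irreducible moduli space of parabolic bundles \cite{MS,Bq,TW}, so it is connected.

We fix an invariant inner product $\langle\,,\rangle$ on the Lie algebra $\mathfrak{k}$ and extend it bilinearly to $\mathfrak{g}=\mathfrak{k}\otimes\mathbb{C}$.
The tangent space $T_\rho\M$ is the image of $H^1_c(\Sigma\setminus D,\mathfrak{k}_\rho)$ in $H^1(\Sigma\setminus D,\mathfrak{k}_\rho)$, and the symplectic form is $\Omega(\alpha,\beta)=\int\langle\alpha\wedge\beta\rangle$.
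Let $\mathcal{A}$ be the ring of functions on $\M$ given by real invariant polynomials in the monodromy matrices.
It is a domain, and its generators embed $\M$ as a Nash manifold, that is, a semi-algebraic analytic manifold.

\subsection{Twist flows}

Let $\gamma$ be a simple closed curve and $L$ the centralizer of $\rho(\gamma)$.
Cutting the flat bundle along $\gamma$ and regluing it by an element of $Z(L)$ gives another point of $\M$.
The Dehn twist $\tau_\gamma$ is the regluing by $\rho(\gamma)$.

Outside a semi-algebraic set of lower dimension, the conjugacy class of $L$ is locally constant.
There the slice theorem lets us write locally
\[
	\rho(\gamma)=c\exp\theta(\rho),\qquad\theta(\rho)\in\mathfrak{s},
\]
where $L$ and $c\in Z(L)$ are fixed and $\mathfrak{s}$ is the Lie algebra of the torus $S=Z(L)^0$.
We get a connected open set $W\subset\M$ with a Nash action of $S$.
By \cite{G1}, this action is Hamiltonian with moment map $\theta$.
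Moreover, for a real polynomial class function $f$ on $K$, the Hamiltonian vector field $v_{f,\gamma}$ of $f(\rho(\gamma))$ is the infinitesimal regluing by the gradient of $f$.
These fields are complete derivations of $\mathcal{A}$, and on $W$ they span the tangent spaces of the $S$-orbits.

Let $S'$ be the quotient of $S$ acting effectively on $W$, and choose $m\geq1$ with $c^m\in S$.
Since $\theta$ is a moment map, at almost every point the image of $d\theta$ is the orthogonal complement of the kernel of $\mathfrak{s}\to\operatorname{Lie}S'$.
Hence $\rho\mapsto\rho(\gamma)^m\in S'$ is a submersion almost everywhere.
So $\tau_\gamma^m$ is an ergodic translation on almost every $S$-orbit.

Next let $\xi\in T_\rho W$, and let $\xi'$ be the infinitesimal regluing by $d\theta(\xi)$.
Then $\Omega(\xi',\xi)=\pm|d\theta(\xi)|^2$, and $d\tau_\gamma^{km}(\xi)$ is the image of $\xi+km\xi'$ under an element of the compact group $S$.
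This is unbounded in $k$ unless $d\theta(\xi)=0$.
We have proved
\begin{lemma}\label{Lem:Twist}
\begin{enumerate}
\item A bounded measurable function invariant under $\tau_\gamma$ is invariant under the flows of all $v_{f,\gamma}$.
\item If $\tau_\gamma$ preserves a Riemannian metric on $\M$, the conjugacy class of $\rho(\gamma)$ is constant on $\M$.
\end{enumerate}
\end{lemma}

We shall use the following condition:
\begin{equation}\label{Eq:T}
	\rho(\gamma)\in Z(K)\,S\quad\text{for every $\gamma$ and almost every $\rho$}.
\end{equation}
It holds for $U(N)$, where $Z(L)$ is connected, and for $SU(N)$.
It passes from $\M$ to $\M\times\M$, which is the space attached to $K\times K$.

\subsection{Hodge norm}

Let $\mathcal{T}$ be the Teichm\"uller space of $(\Sigma,D)$ and let $t\in\mathcal{T}$.
We denote by $H^{1,0}_t$ the space of square integrable holomorphic $1$-forms on $\Sigma\setminus D$ with values in $\mathfrak{g}_\rho$.
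By Hodge theory \cite{Zu}, every $\xi\in T_\rho\M$ is uniquely of the form $\phi+\bar\phi$ with $\phi=\xi^{1,0}\in H^{1,0}_t$.
The $L^2$-norm $\|\xi\|_t$ of this representative is the least norm of a closed form in the class $\xi$.
It defines a Riemannian metric on $\M$ compatible with $\Omega$, so its volume form is the symplectic one for every $t$.
For $\phi,\psi\in H^{1,0}_t$, the product $\langle\phi,\psi\rangle$ is an integrable holomorphic quadratic differential, that is, a cotangent vector of $\mathcal{T}$.

We now vary $t$.
Choose smooth Beltrami differentials $\mu_j$, compactly supported in $\Sigma\setminus D$, whose classes form a basis of $T_t\mathcal{T}$.
Then $\mu=\sum s_j\mu_j$ gives holomorphic coordinates $s$ near $t$.
On $L^2$-forms of type $(0,1)$, let $\mathsf{P}$ be the harmonic projection.
Let $\mathsf{S}$ be the operator of norm one which kills the harmonic forms and sends $\bar\partial u$ to $\partial u$ for compactly supported $u$.
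For $\psi\in H^{1,0}_t$, set $\alpha=(1-\mathsf{S}\mu)^{-1}\psi$.
The form $\alpha+\mu\alpha$ is closed and of type $(1,0)$ for the structure $s$, and its class is
\[
	\psi+Z(s)\psi,\qquad Z(s)=\mathsf{P}\mu(1-\mathsf{S}\mu)^{-1}.
\]
By dimension, these classes fill $H^{1,0}_s$.
Therefore $\log\|\xi\|_s=\log\sqrt2+\sup_\psi F_\psi(s)$, where
\begin{equation}\label{Eq:F}
	F_\psi(s)=\log|\Omega(\xi,\psi+Z(s)\psi)|-\frac12\log\left(\|\psi\|^2-\|Z(s)\psi\|^2\right).
\end{equation}
As $Z(s)$ is holomorphic, both terms of \eqref{Eq:F} are plurisubharmonic.

At $s=0$ the supremum is attained at $\psi=\phi$.
Hence the differential of $\log\|\xi\|$ at $t$ is
\[
	\mu\mapsto\operatorname{Re}\frac{\Omega(\phi,\mu\phi)}{\Omega(\bar\phi,\phi)},
\]
whose absolute value is at most $\|\mu\|_\infty$.

Finally suppose that $\|\xi\|_s$ is constant.
Then $F_\phi$ has a maximum at $0$, so it is constant and both of its terms are pluriharmonic.
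The second term has a minimum at $0$, which forces $Z(s)\phi=0$.
Thus $\mathsf{P}\mu_j\phi=0$ for all $j$, which says that every $\langle\phi,\psi\rangle$ annihilates $T_t\mathcal{T}$.
We obtain
\begin{lemma}\label{Lem:Hodge}
Let $\xi\in T_\rho\M$ be non-zero and $\phi=\xi^{1,0}\in H^{1,0}_t$.
\begin{enumerate}
\item The function $\log\|\xi\|$ on $\mathcal{T}$ is plurisubharmonic, and it is $1$-Lipschitz for the Teichm\"uller metric.
Its differential at $t$ vanishes if $\langle\phi,\phi\rangle=0$.
\item If $\|\xi\|$ is constant on $\mathcal{T}$, then
\begin{equation}\label{Eq:Kernel}
	\langle\phi,\psi\rangle=0\quad\text{for all }\psi\in H^{1,0}_t.
\end{equation}
\end{enumerate}
\end{lemma}

\section{Invariant hypersurfaces}\label{Sec:Wall}

Let $O\subset\M$ be a semi-algebraic set which is neither null nor conull.
Its \emph{wall} is the set $H$ of points all of whose neighborhoods meet both $O$ and its complement in positive measure.
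The wall is closed, semi-algebraic and non-empty.
It has pure codimension one, because a semi-algebraic set of higher codimension does not separate a ball.
At a smooth point of $H$, we write the conormal as $\Omega(\xi,\cdot)$.
We call $H$ \emph{characteristic} for $t$ if $\xi^{1,0}$ satisfies \eqref{Eq:Kernel} at the general points of $H$.
The aim of this section is to produce a characteristic wall from a non-ergodic action.

\subsection{Construction of a wall}

Assume that \eqref{Eq:T} holds and that the action is not ergodic.
Let $\mathfrak{L}$ be the Lie algebra generated by all $v_{f,\gamma}$, and let $k$ be its rank at a general point.

Suppose first that $k=\dim\M$.
By Lemma \ref{Lem:Twist}, the indicator function of an invariant set is killed by $\mathfrak{L}$ in the sense of distributions.
It is therefore locally constant outside the proper algebraic subset on which the rank drops.
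So every invariant set is semi-algebraic up to a null set.

Suppose next that $k<\dim\M$.
Near a general point $p$, the algebra $\mathfrak{L}$ defines a foliation of dimension $k$, and the tori of finitely many curves suffice to generate it.
Consider maps
\[
	(s_1,\ldots,s_j)\mapsto s_j\cdots s_1p,
\]
where each $s_i$ lies near the identity in a circle subgroup of one of these tori.
If such a map is an immersion on an open set and $j<k$, its image is not tangent to all the circle actions, for otherwise it would be tangent to their brackets.
We can then append one more circle and get an immersion of dimension $j+1$.
When $j=k$, we let $p$ vary in a Nash transversal and obtain a local Nash diffeomorphism.
Its inverse provides a non-constant local Nash function killed by $\mathfrak{L}$.

This function is algebraic over the fraction field of $\mathcal{A}$.
The coefficients of its monic minimal polynomial are killed by $\mathfrak{L}$, and one of them is non-constant.
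We have thus found a non-constant rational function $F$ invariant under all the tori $S$.

Write $Z(K)=Z(K)^0Z_1$ with $Z_1$ finite.
The finite group $\operatorname{Hom}(H_1(\Sigma),Z_1)$ acts on $\M$ and permutes the fields $v_{f,\gamma}$.
Replacing $F$ by a non-constant elementary symmetric function of its translates, we make it invariant under this group as well.
By \eqref{Eq:T}, the function $F$ is now invariant under all Dehn twists, and these generate $\Gamma$.
For a suitable constant $c$, we take $O=\{F>c\}$.
In both cases we get
\begin{proposition}\label{Prop:Wall}
If \eqref{Eq:T} holds and the action of $\Gamma$ is not ergodic, then $\M$ contains a $\Gamma$-invariant wall.
\end{proposition}

\subsection{Area of a wall}

Let $H$ be a $\Gamma$-invariant wall.
We denote by $A(t)$ the area of its smooth part for the metric $\|\cdot\|_t$.
This is a $\Gamma$-invariant function on $\mathcal{T}$.

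We first check that $A(t)$ is finite, since $\M$ need not be compact.
Let $\mathcal{R}\subset K^{2g}\times\prod_a\mathcal{C}_a$ be the manifold of representations lying over $\M$, with the induced metric.
A unit tangent vector of $\mathcal{R}$ gives a cocycle, hence a flat affine bundle on $\Sigma\setminus D$.
Fix a finite covering by discs and by punctured discs around $D$.
The affine bundle has flat sections on the members of this covering whose differences are bounded independently of $\rho$, because $K$ is compact and the classes $\mathcal{C}_a$ are fixed.
Gluing them by a fixed partition of unity and differentiating, we get a closed representative of bounded $L^2$-norm.
So the projection $\mathcal{R}\to\M$ has bounded differential.
A semi-algebraic section over $H$ is a bounded semi-algebraic set of dimension $\dim H$, and such a set has finite area.
Hence $A(t)<\infty$.

Fix $t_0\in\mathcal{T}$.
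Let $d\sigma$ be the area element of $H$ for $t_0$, and normalize the conormal by $\|\xi\|_{t_0}=1$.
The volume form of $\M$ does not depend on $t$, and the covector $\Omega(\xi,\cdot)$ has norm $\|\xi\|_t$.
Therefore
\begin{equation}\label{Eq:Area}
	A(t)=\int_H\|\xi\|_t\,d\sigma.
\end{equation}
By Lemma \ref{Lem:Hodge}, the function $\log A$ is plurisubharmonic and $1$-Lipschitz.

It descends to a smooth quasi-projective finite cover of the moduli space $\mathcal{T}/\Gamma$.
Pull it back to a smooth connected algebraic curve, and let $q$ be a coordinate at a puncture of this curve.
The Teichm\"uller metric is the Kobayashi metric \cite{Ro,EK}, so
\[
	\log A=O(\log\log|q|^{-1})\quad(q\to0).
\]
A subharmonic function with this growth is bounded above near $q=0$.
It extends to the compactified curve and is constant.
Any two points are joined by such a curve, so $A$ is constant on $\mathcal{T}$.

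The integrand of \eqref{Eq:Area} satisfies the sub-mean value inequality on every holomorphic disc, and its integral satisfies the equality.
By continuity, $\|\xi\|_t$ is pluriharmonic in $t$ at every smooth point of $H$.
A positive pluriharmonic function with plurisubharmonic logarithm is constant.
So $H$ is characteristic by Lemma \ref{Lem:Hodge}.

We apply this to $\M\times\M$.
If the action on $\M$ is not weakly mixing, we get a set $O\subset\M\times\M$ with a characteristic wall.
After exchanging the factors if necessary, the slices $O\cap(\M\times\{\rho\})$ are neither null nor conull for a set of $\rho$ of positive measure.
A general slice is transverse to a stratification adapted to $O$.
The conormal of its wall is then the first component of the conormal in $\M\times\M$, and it satisfies \eqref{Eq:Kernel}.
We conclude
\begin{theorem}\label{Thm:Criterion}
If \eqref{Eq:T} holds and the action of $\Gamma$ is not weakly mixing, then $\M$ contains a wall which is characteristic for every $t\in\mathcal{T}$.
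\end{theorem}

\section{Quadratic Hitchin flows}\label{Sec:Hitchin}

We now take $K=U(N)$ and fix a complex structure $t$.
The Mehta-Seshadri theorem \cite{MS,Bq} identifies $\M$ with a smooth irreducible variety of stable parabolic bundles $E$.
Let $d>0$ be its complex dimension.
The cotangent space $T^*_E\M=H^{1,0}_t$ consists of the Higgs fields $\phi$ with simple poles on $D$ whose residues lower the flags strictly.
Up to a constant, $\xi^{1,0}$ is the $(1,0)$-part of the covector $\Omega(\xi,\cdot)$.
We write $\pi\colon T^*\M\to\M$ for the projection.
Let
\[
	h\colon T^*\M\to B,\qquad h(E,\phi)=\det(\eta-\phi),
\]
be the Hitchin map \cite{Hi}, where $B$ is the closure of its image and $\eta$ is the tautological $1$-form on $T^*\Sigma$.

\subsection{The general spectral curve}

For arbitrary classes $\mathcal{C}_a$, the general spectral curve may be reducible and non-reduced.
We determine its components away from the zero section.

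\emph{Step 1. A lower bound for $\dim B$.}
A general $E$ has no non-zero nilpotent Higgs field; we recall Laumon's argument \cite{La}.
Otherwise, by generic smoothness, the filtration by the kernels of the powers of such a field $\phi$ would follow every first order deformation of $E$.
Every tangent vector would be represented by a cocycle preserving this filtration.
Its trace pairing with $\phi$ vanishes, so $\phi=0$.
It follows that the weighted homogeneous map $h\colon T^*_E\M\to B$ is finite for general $E$.
In particular $\dim B\geq d$.

\emph{Step 2. A symplectic surface.}
Take $w\geq\max(N,4)$ and a Galois covering $Y\to\Sigma$, with group $\Delta$, which has ramification index $w$ over $D$ and is unramified elsewhere.
Let $X$ be the minimal resolution of $T^*Y/\Delta$.
It carries the symplectic form $d\eta$ and the scaling action of $\mathbb{C}^*$.
It contains the strict transform $\Theta_0$ of the zero section and, for each $a\in D$, a chain of $(-2)$-curves $\Theta_{a,1},\ldots,\Theta_{a,w-1}$ with $\Theta_{a,1}$ meeting $\Theta_0$.
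If $z$ is a coordinate at $a$ and $\eta=y\,dz/z$, the order along $\Theta_{a,k}$ is the monomial valuation
\begin{equation}\label{Eq:Val}
	\ord_{a,k}(z)=k,\qquad\ord_{a,k}(y)=1.
\end{equation}

For general $(E,\phi)$ with image $b\in B$, we factor
\[
	\det(\eta-\phi)=\eta^{n_0}P_1^{n_1}\cdots P_r^{n_r}
\]
over the function field of $\Sigma$, where the $P_i\neq\eta$ are distinct, monic and irreducible of degrees $N_i$.
Let $C_i\subset X$ be the irreducible compact curve defined by $P_i$, with geometric genus $g_i$ and arithmetic genus $p_i$.
The form $\eta$ is holomorphic and non-zero on its normalization.
Hence $g_i\geq1$ and $C_i^2=2p_i-2\geq0$.

Near $b$, the normalizations form a smooth family.
Contracting $d\eta$ with a first order deformation gives a holomorphic $1$-form on each of them, and these forms all vanish only if no $P_i$ moves.
Therefore
\begin{equation}\label{Eq:Lower}
	d\leq\dim B\leq\sum_ig_i.
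\end{equation}

\emph{Step 3. The opposite inequality.}
Assigning weights in $w^{-1}\mathbb{Z}$ to the flags, we regard $(E,\phi)$ as a $\Delta$-equivariant Higgs bundle on $Y$ \cite{Bi}, hence as an equivariant sheaf with compact support on $T^*Y$.
The derived McKay equivalence \cite{BKR} turns it into a complex $F$ with compact support on $X$, which is the original sheaf away from the exceptional curves; cf. \cite{Gr}.
Writing $e(F)=\dim\operatorname{Ext}^1(F,F)$, we have $e(F)=\dim T^*\M=2d$.

We use Mukai's lemma (cf. \cite{HMS}): if $F'\to F\to F''$ is an exact triangle with compact supports and $\operatorname{Hom}(F',F'')=0$, then
\[
	e(F')+e(F'')\leq e(F).
\]
Indeed, in the spectral sequence of the filtered complex $R\operatorname{Hom}(F,F)$, the only differentials involving these two $\operatorname{Ext}^1$ groups start at $\operatorname{Hom}(F',F'')$ or end at its Serre dual $\operatorname{Ext}^2(F'',F')$.

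We apply it first to the truncations of $F$, which gives $e(\mathcal{H}^0F)\leq2d$.
We then divide $\mathcal{H}^0F$ by its largest subsheaf supported on the curves $\Theta$ and finitely many points.
The result is a pure sheaf $G$ with support $\bigcup C_i$ and $e(G)\leq2d$.

Let $G_I$ be the part of $G$ on a connected component $\bigcup_{i\in I}C_i$.
By the Riemann-Roch theorem and Serre duality,
\begin{equation*}\begin{split}
	e(G_I)&\geq c_1(G_I)^2+2\geq\Bigl(\sum_{i\in I}C_i\Bigr)^2+2\\
	&=2\sum_{i\in I}p_i+2\Bigl(\sum_{i<j\text{ in }I}C_i\cdot C_j-|I|+1\Bigr)\geq2\sum_{i\in I}g_i.
\end{split}\end{equation*}
In view of \eqref{Eq:Lower}, all these inequalities are equalities.
So $\dim B=\sum g_i=d$, the curves $C_i$ are smooth, and $C_i\cdot C_j\leq1$ for $i\neq j$.

\emph{Step 4. Linear systems.}
Let $V_i$ be the space of polynomials $R=\sum_{j=1}^{N_i}b_j\eta^{N_i-j}$, with meromorphic $j$-differentials $b_j$ on $\Sigma$, such that $R/P_i$ has no pole on $X$ outside $C_i$.
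The Poincar\'e residue
\[
	\omega_R=R/P_i'(\eta)
\]
embeds $V_i$ in $H^0(C_i,K_{C_i})$.
The orders of $P_i$ along the curves $\Theta$ are constant near $b$, so $P_i$ moves within the affine space $P_i+V_i$.
By dimension, the injections
\begin{equation}\label{Eq:Tangent}
	T_bB\to\bigoplus_iV_i\to\bigoplus_iH^0(C_i,K_{C_i})
\end{equation}
are bijections.

Suppose that $C_i$ meets $C_j$ at a point $p$, with $i\neq j$.
Choose $R\in V_i$ with $\omega_R(p)\neq0$.
Then $R/P_i$ has exactly one simple pole on $C_j$, which is impossible as $g_j\geq1$.
So the curves are disjoint.

If $r\geq2$, some rescaling $\lambda C_j$ passes through a general point of $C_i$.
Since $C_i\cdot\lambda C_j=0$, we get $C_i=\lambda C_j$.
Hence $C_i^2=0$ and $g_i=1$.
We summarize this as follows.
\begin{proposition}\label{Prop:Curve}
The map $(\pi,h)\colon T^*\M\to\M\times B$ is dominant and generically finite.
For general $b$, the curve $C=\bigcup C_i$ is smooth, the maps \eqref{Eq:Tangent} are bijective, and one of the following holds.
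\begin{enumerate}
\item[{\rm(I)}] $C$ is connected of genus $d\geq2$, and $B$ is birational to $P_1+V_1$.
\item[{\rm(II)}] $C$ consists of $d$ rescalings of one curve of genus one, and the scaling factors are local coordinates on $B$.
\end{enumerate}
\end{proposition}

We write $x\colon C\to\Sigma$ for the projection and $\tr_x$ for its trace.
If $R=b_2\eta^{N_1-2}$ belongs to $V_1$, Euler's identity gives
\begin{equation}\label{Eq:Euler}
	\tr_x\omega_R=0,\qquad\tr_x(\eta\,\omega_R)=b_2.
\end{equation}
As $P_1$ is monic, $\ord_{a,k}(P_1/\eta^{N_1})\leq0$.
By \eqref{Eq:Val}, for $N_1\geq2$ we therefore have $b_2\eta^{N_1-2}\in V_1$ whenever
\begin{equation}\label{Eq:Poles}
	\text{$b_2$ has only simple poles, at points $a$ with }\ord_{a,1}(P_1/\eta^{N_1})<0.
\end{equation}

\subsection{Linearization}

Let $v\in H^1(\Sigma,T_\Sigma(-D))$, represented by vector fields on small punctured discs outside $D$.
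Regluing $E$ by $1+\varepsilon\,v\phi$, which commutes with $\phi$, defines a holomorphic vector field $\Xi_v$ on $T^*\M$ tangent to the fibers of $h$.
It is the Hitchin flow of the quadratic Hamiltonian $\frac12\langle v,\tr\phi^2\rangle$.

Fix a general $b$ and a small Zariski open subset $U$ of a component of $h^{-1}(b)$.
By Proposition \ref{Prop:Curve}, we may assume that $\pi\colon U\to\M$ is \'etale.
We may also assume that the kernels of $x^*\phi-\eta$ form a family of subbundles of $x^*E$, of rank $k_i\geq1$ on $C_i$.
Their determinants define a morphism $\Lambda\colon U\to\operatorname{Pic}(C)$.
Since $v\phi$ acts on the kernel as $v\eta$, we have
\[
	d\Lambda(\Xi_v)=(k_i[v\eta])_i\in\bigoplus_iH^1(C_i,\mathcal{O}).
\]
These vectors are constant on $U$, and they form a complex subspace $L_b\subset H^1(C,\mathcal{O})$.

Let $p\in C_i$ be a general point and $z$ a coordinate at $x(p)$.
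Let $\Pi$ be the projector onto the generalized eigenspace of $\phi$ belonging to the sheet through $p$.
Regluing by $1+\varepsilon\Pi/z$ gives a tangent vector of $U$, whose image under $d\Lambda$ is $k_i$ times the class of the principal part $1/z$ at $p$.
Such classes span the $d$-dimensional space $H^1(C,\mathcal{O})$.
After shrinking $U$, we obtain
\begin{lemma}\label{Lem:Linear}
The map $\Lambda$ is a finite \'etale covering of a Zariski open subset $U'$ of a component of $\operatorname{Pic}(C)$.
It carries the flows of the fields $\Xi_v$ to the translations by $L_b$.
\end{lemma}

\subsection{Density of the flows}

From now on in this section, we assume that
\begin{equation}\label{Eq:Nonzero}
	\tr\phi^2\text{ does not vanish identically on }T^*\M.
\end{equation}
We show that $L_b$ has dense image in $\operatorname{Pic}^0(C)$ for $b$ outside a countable union of proper real analytic subsets.
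By Kronecker's theorem and Serre duality, we must exclude non-zero classes $c=(c_i)\in H^1(C,\mathbb{Q})$ with
\begin{equation}\label{Eq:Resonance}
	\sum_ik_i\tr_x(\eta\,c_i^{1,0})=0.
\end{equation}

In case (II), identify each $C_i$ with one fixed curve.
Then $\eta=\lambda_i\eta_0$ and $c_i^{1,0}=u_i\eta_0$ for a fixed form $\eta_0$, and $\tr_x\eta_0^2\neq0$ by \eqref{Eq:Nonzero}.
The relation \eqref{Eq:Resonance} reads $\sum k_iu_i\lambda_i=0$.
It holds only on countably many hyperplanes in the coordinates $\lambda_i$.

Consider case (I).
Let $B^\circ\subset P_1+V_1$ be a small Zariski open set, $\mathcal{X}\to B^\circ$ the family of curves, and $\mathbb{H}$ the local system $H^1(C,\mathbb{Q})$.
For a locally flat class $c$, the condition \eqref{Eq:Resonance} is real analytic in $b$.
Outside a countable union of proper real analytic subsets, its solutions therefore form the stalk of a local subsystem $\mathbb{L}\subset\mathbb{H}$.
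We have to prove $\mathbb{L}=0$.

We determine the flat endomorphisms of $\mathbb{H}$ by a classical argument on correspondences; cf. \cite{CG}.
Let $X^\circ$ be the cotangent bundle of an affine open subset of $\Sigma\setminus D$ on which $K_\Sigma$ is trivial.
Let $\mathcal{W}\subset X^\circ\times X^\circ$ be the set of pairs of points imposing independent linear conditions on $V_1$.
The variety
\[
	\mathcal{Y}^\circ=\{(p,p',P)\in\mathcal{W}\times(P_1+V_1)\mid P(p)=P(p')=0\}
\]
is an affine bundle over $\mathcal{W}$.
It and $\mathcal{X}\times_{B^\circ}\mathcal{X}$ are smooth open subsets of the same incidence variety.
Let $\mathcal{Y}$ be a smooth compactification of their union, on which the map to $\Sigma\times\Sigma$ extends.

By the global invariant cycle theorem \cite[4.1.1]{De}, a flat endomorphism of $\mathbb{H}$ is induced by the restriction to $C\times C$ of a class in $H^2(\mathcal{Y},\mathbb{Q})$.
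The image of this group in $H^2(\mathcal{Y}^\circ)=H^2(\mathcal{W})$ is the part of weight two \cite[3.2.17]{De}.
That part comes from $\Sigma\times\Sigma$, since $\mathcal{W}$ is open in $\Sigma\times\Sigma\times\mathbb{A}^2$.
Hence $H^2(\mathcal{Y},\mathbb{Q})$ is spanned by classes from $\Sigma\times\Sigma$ and by divisors in $\mathcal{Y}\setminus\mathcal{Y}^\circ$.

By \eqref{Eq:Tangent}, the space $V_1$ cuts out the complete canonical system on $C$.
So these divisors meet $C\times C$ only in fibers of the two projections, in the diagonal and, if $C$ is hyperelliptic, in the graph of its involution.
All of them act on $H^1(C)$ as scalars.
Write $\mathbb{H}=x^*H^1(\Sigma)\oplus\mathbb{H}'$ with $\mathbb{H}'=\ker x_*$.
We have shown that every flat endomorphism preserves the two summands and is scalar on $\mathbb{H}'$.
As $\mathbb{H}$ is semisimple \cite[4.2.6]{De}, it follows that
\[
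	\mathbb{L}=\mathbb{L}_0\quad\text{or}\quad\mathbb{L}=\mathbb{L}_0\oplus\mathbb{H}',\qquad\mathbb{L}_0\subset x^*H^1(\Sigma).
\]

If $g=0$ and $\mathbb{L}\neq0$, then $\mathbb{L}=\mathbb{H}$.
So $\tr_x\eta^2=0$, contrary to \eqref{Eq:Nonzero}.

Let $g\geq1$.
For $c=x^*c_0\in\mathbb{L}_0$, the relation \eqref{Eq:Resonance} says $c_0^{1,0}\tr\phi=0$.
The general $\phi$ has non-zero trace, so $\mathbb{L}_0=0$.
If $\mathbb{H}'\neq0$, then $N_1\geq2$, and a non-zero holomorphic quadratic differential $b_2$ satisfies \eqref{Eq:Poles}.
By \eqref{Eq:Euler}, the relation \eqref{Eq:Resonance} fails on $\mathbb{H}'$.
This proves
\begin{proposition}\label{Prop:Dense}
Under the assumption \eqref{Eq:Nonzero}, the space $L_b$ has dense image in $\operatorname{Pic}^0(C)$ for almost every $b$.
\end{proposition}

\subsection{Absence of characteristic walls}

Suppose that $O\subset\M$ has a characteristic wall $H$.
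At a point $(E,\psi)$, the field $\Xi_v$ projects to the class of $v\psi$.
If $\phi$ is the $(1,0)$-part of the conormal of $H$ at $E$, its pairing with this class is $\langle v,\tr\phi\psi\rangle=0$.
So the real vector fields underlying the $\Xi_v$ are tangent to $\pi^{-1}(H)$ at its general points.
By the Gauss-Green formula, they kill the indicator function of $\pi^{-1}(O)$ as a distribution.
Their local flows thus preserve $\pi^{-1}(O)$ up to null sets, and hence preserve $\pi^{-1}(H)$.

The same argument applies to a characteristic wall in a connected finite Nash covering of $\M$.
In that case we let $H$ be its image, which is again closed of codimension one, with $\pi^{-1}(H)$ invariant.

Choose $b$ as in Proposition \ref{Prop:Dense} and set $H'=\Lambda(U\cap\pi^{-1}(H))$.
This is a closed null subset of $U'$.
It is non-empty, because the complement of $\pi(U)$ has real codimension at least two.
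Take $u\in H'$.
The set $\{l\in L_b\mid u+l\in U'\}$ is the complement of a proper complex analytic subset of $L_b$, so it is connected and dense.
In this set, the condition $u+l\in H'$ is closed, and it is open by Lemma \ref{Lem:Linear}.
Hence $H'$ contains $(u+L_b)\cap U'$, which is dense in $U'$.
This contradiction gives
\begin{theorem}\label{Thm:NoWall}
If \eqref{Eq:Nonzero} holds for the complex structure $t$, then no connected finite Nash covering of $\M$ contains a wall which is characteristic for $t$.
\end{theorem}

\section{Ergodicity of the Painlev\'e systems}\label{Sec:Main}

We now combine the two preceding sections to prove Theorem \ref{Thm:Main}.

\subsection{The dichotomy}

For $K=U(N)$, Theorems \ref{Thm:Criterion} and \ref{Thm:NoWall} show that the action is weakly mixing as soon as \eqref{Eq:Nonzero} holds for one complex structure.

If $g\geq1$, the scalar Higgs fields give \eqref{Eq:Nonzero}.
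For $K=SU(N)$, tensoring with characters defines a finite covering
\[
	\M_{SU(N)}\times U(1)^{2g}\to\M_{U(N)}.
\]
A characteristic wall in the first factor would give one in the product, which Theorem \ref{Thm:NoWall} excludes.
This proves part 1.

If $g=0$, the spaces for $SU(N)$ are among those for $U(N)$.
Suppose that \eqref{Eq:Nonzero} fails for every $t$.
By Lemma \ref{Lem:Hodge}, the metric $\|\cdot\|_t$ is then independent of $t$, so it is $\Gamma$-invariant.
By Lemma \ref{Lem:Twist}, the spectrum of every simple closed curve is constant.
Hence one non-constant spectrum implies weak mixing.
If all these spectra are constant, so are the moment maps $\theta$, and the tori $S$ act trivially.
Since $\rho(\gamma)\in S$, the Dehn twists act trivially as well.
This proves part 2.

\subsection{The numerical condition}

It remains to derive \eqref{Eq:Nonzero} from the hypotheses of part 3.

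Near $a\in D$, write $\phi=\Phi(z)\,dz/z$ in a basis adapted to the flag, so that $\Phi(0)$ is strictly block lower triangular.
For the valuation \eqref{Eq:Val}, the blocks of $y-\Phi$ below, on and above the diagonal have orders at least $0$, $1$ and $k$.
Mark the $k$ largest diagonal blocks, or all of them if there are fewer.
Let $c_j$ be the number of marked blocks among the first $j$.
The block $(i,j)$ has order at least $c_j-c_{i-1}$, whence
\[
	\ord_{a,k}\det(y-\Phi)\geq m_{a,1}+\cdots+m_{a,k}.
\]
Consequently the divisor of $\det(\eta-\phi)/\eta^N$ on $X$ is $\sum n_iC_i+Z-\beta$, where $Z\geq0$ is supported on the curves $\Theta$ and
\[
	\beta=N\Theta_0+\sum_{a,k}(N-m_{a,1}-\cdots-m_{a,k})\,\Theta_{a,k}.
\]
As $\Theta_0^2=-2$, we find
\begin{gather*}
	\beta\cdot\Theta_0=\sum_a(N-m_{a,1})-2N\geq0,\qquad
	\beta\cdot\Theta_{a,k}=m_{a,k}-m_{a,k+1}\geq0,\\
	\beta^2=\sum_a\Bigl(N^2-\sum_km_{a,k}^2\Bigr)-2N^2=2d-2.
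\end{gather*}

Let $\mathcal{C}_a$ be non-scalar, and suppose that $\ord_{a,1}(P_1/\eta^{N_1})=0$.
By Proposition \ref{Prop:Curve}, the same holds for every $P_i$.
So $Z$ contains $\Theta_{a,1}$ with multiplicity $N-m_{a,1}\geq1$.
Intersecting the divisor of $P_i/\eta^{N_i}$ with $\Theta_{a,1}$ gives $C_i\cdot\Theta_{a,1}\geq N_i$, and $N_i\geq2$ because $g_i>g=0$.
Hence $\beta\cdot C_i\geq C_i^2+2=2g_i$, and
\[
	2d-2=\beta\cdot\Bigl(\sum_in_iC_i+Z\Bigr)\geq2\sum_ig_i=2d,
\]
which is absurd.

Thus $\ord_{a,1}(P_1/\eta^{N_1})<0$ at four points at least.
There is a non-zero quadratic differential $b_2$ on $\mathbb{P}^1$ with simple poles at four such points, and it satisfies \eqref{Eq:Poles}.
By \eqref{Eq:Tangent}, the polynomial $b_2\eta^{N_1-2}$ defines a tangent vector of $B$.
The derivative of $\tr\phi^2$ along it is $-2n_1b_2\neq0$.
This gives \eqref{Eq:Nonzero} and completes the proof of Theorem \ref{Thm:Main}.

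\appendix

\section{Other compact groups}\label{Sec:Other}

Let $K$ be simple and simply connected, with complexification $G$.
Let $g=0$ and $D=\{a_1,\ldots,a_m\}\subset\mathbb{C}$ with $m\geq4$, and let all the classes be regular.
We apply Theorem \ref{Thm:Criterion} without using spectral curves.

\subsection{Twist tori}

We first verify \eqref{Eq:T}.
A simple closed curve $\gamma$ cuts the sphere into two parts, and we may assume that each contains a puncture.
Let $\mathfrak{a}'$ and $\mathfrak{a}''$ be the infinitesimal centralizers of the two restrictions of $\rho$.
They are abelian, because each centralizes a regular element.

Where the type of $L$ is locally constant, the restriction $T_\rho\M\to H^1(\gamma,\mathfrak{k}_\rho)=\mathfrak{l}$ takes values in the center of $\mathfrak{l}=\operatorname{Lie}L$.
Its adjoint with respect to $\Omega$ is the infinitesimal regluing $\mathfrak{l}\to T_\rho\M$, whose kernel is $\mathfrak{a}'+\mathfrak{a}''$ by the Mayer-Vietoris sequence.
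Hence $[\mathfrak{l},\mathfrak{l}]\subset\mathfrak{a}'+\mathfrak{a}''$.
Projecting along the center, we see that the compact semisimple algebra $[\mathfrak{l},\mathfrak{l}]$ has dimension at most twice its rank, so it vanishes.
Thus $\rho(\gamma)$ is regular, and $L$ is a maximal torus since $K$ is simply connected.
This gives \eqref{Eq:T}.

\subsection{The quadratic pairing}

The space $\M$ is an open subset of the moduli space of stable parabolic $G$-bundles with Borel reductions at $D$ \cite{TW}.
Outside a proper complex subvariety, the bundle is trivial and the Borel subalgebras are in general position.
Denoting their nilradicals by $\mathfrak{n}_i$, we have
\begin{equation}\label{Eq:Gaudin}
	H^{1,0}_t=\Bigl\{\sum_i\frac{u_i\,dz}{z-a_i}\Bigm|u_i\in\mathfrak{n}_i,\ \sum_iu_i=0\Bigr\}.
\end{equation}
We claim that \eqref{Eq:Kernel} has no non-zero solution in this space for general $\mathfrak{n}_i$.

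Fix a decomposition $\mathfrak{g}=\mathfrak{n}_-\oplus\mathfrak{h}\oplus\mathfrak{n}_+$.
Let $e$ and $f$ be the sums of the positive and of the negative Chevalley generators.
We take
\[
	\mathfrak{n}_2=\mathfrak{n}_-,\quad
	\mathfrak{n}_3=\exp(\varepsilon\operatorname{ad}f)\,\mathfrak{n}_+,\quad
	\mathfrak{n}_4=\exp(\varepsilon\operatorname{ad}e)\,\mathfrak{n}_-,
\]
and $\mathfrak{n}_i=\mathfrak{n}_+$ for the other $i$.
Divide the $\mathfrak{h}$-component of the equation $\sum u_i=0$ by $\varepsilon$, and let $\varepsilon\to0$.
The equations become
\[
	\sum_{i\neq2,4}u_i=0,\qquad u_2+u_4=0,\qquad
	(u_3)_\alpha=(u_4)_{-\alpha}\quad(\alpha\text{ simple}).
\]
They are independent, so the spaces \eqref{Eq:Gaudin} have the generic dimension and converge to the solution space.

This limit is an orthogonal sum of subspaces indexed by the positive roots $\alpha$.
On each of them, the pairing is a non-zero multiple of $\phi_\alpha\psi_{-\alpha}+\phi_{-\alpha}\psi_\alpha$, and there is an element $\psi$ with $\psi_\alpha\psi_{-\alpha}\neq0$.
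Let $\phi$ lie in the kernel of the pairing on this subspace.
Pairing $\phi$ with itself shows that one of the forms $\phi_{\pm\alpha}$ vanishes, and pairing it with $\psi$ shows that the other does.
So the kernel is zero in the limit.
This is an open condition, and the claim follows.

A characteristic wall would therefore lie in a proper complex subvariety, which is impossible for a real hypersurface.
By Theorem \ref{Thm:Criterion}, we obtain
\begin{theorem}
Let $K$ be a compact, simple and simply connected Lie group.
If $g=0$, $|D|\geq4$, all classes $\mathcal{C}_a$ are regular and $\M$ is non-empty, then the action of $\Gamma$ on $\M$ is weakly mixing.
\end{theorem}

\end{document}
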